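\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\mathcal D}
\def\M{\mathsf M}
\def\V{\mathsf V}
\def\N{\mathsf N}
\def\T{\mathsf T}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\def\dist{\operatorname{dist}}
\def\size{\operatorname{size}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[Endpoint bounds for monotone and convex regions]{Endpoint bounds for the bilinear multipliers of monotone and convex regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Demeter and Di Plinio conjectured that the bilinear Hilbert transform and its Walsh model map $L^{p_1}\times L^{p_2}$ into $L^{\frac23,\infty}$ when $p_1,p_2>1$ and $\frac1{p_1}+\frac1{p_2}=\frac32$. For multipliers singular along a fixed nondegenerate line, this estimate is now known. We prove it for the region above an arbitrary nondecreasing curve, with a constant independent of the curve. If the curve is smooth and is not a line, then $\frac23$ is the exact endpoint. We also show that the multiplier of every planar convex set maps $L^p\times L^{p'}$ into $L^{1,\infty}$ for $1<p<\infty$, a case left open by Grafakos and Li for the disc. This determines all weak and strong type exponents for both classes. The main tool is a sewing lemma for random triangulations of the curve.
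\end{abstract}
\maketitle

\section{The frequency plane and the multiplier of a region}

\subsection{The frequency plane}
Let $\widehat f(\xi)=\int f(x)\e^{-2\pi ix\xi}\,\d x$. For an interval $\omega$, let $S_\omega$ be the Fourier multiplier with symbol $\one_\omega$. To a measurable set $\Omega\subset\R^2$ we associate
$$
\T_\Omega(f_1,f_2)(x)=\int_\Omega\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\e^{2\pi ix(\xi_1+\xi_2)}\,\d\xi,\qquad
\Lambda_\Omega(f_1,f_2,f_3)=\int\T_\Omega(f_1,f_2)f_3,
$$
initially for Schwartz functions. We identify $\R^2$ with
$$\Pi=\{\xi\in\R^3:\xi_1+\xi_2+\xi_3=0\},$$
so that $\Lambda_\Omega$ is the integral of $\prod_\nu\widehat{f_\nu}(\xi_\nu)$ over $\Omega$. Throughout, $\frac1{p_3}=\frac1{p_1}+\frac1{p_2}$. We write $\D$ for the dyadic intervals, $c(I)$ for the center of $I$, and $\M$ for the Hardy--Littlewood maximal operator.

\subsection{Monotone regions and staircases}
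Call $\Omega$ \emph{monotone} if, together with $(\xi_1,\xi_2)$, it contains every $(\xi_1',\xi_2')$ with $\xi_1'\le\xi_1$ and $\xi_2'\ge\xi_2$. The half-plane $\{\xi_2>\xi_1\}$ gives the bilinear Hilbert transform, up to a constant factor and a multiple of $f_1f_2$. In general the boundary has no smoothness, and its slope may degenerate differently at every location and scale.

We will work with finite approximations. Let $(i,j,l)$ be a permutation of $(1,2,3)$. Take points $P_0,\dots,P_N\in\Pi$ whose $i$-th and $j$-th coordinates are strictly increasing, and let $\omega^\nu_{ab}$ be the open interval between the $\nu$-th coordinates of $P_a$ and $P_b$. The set
\begin{equation}\label{stair}
\bigcup_{0<v<N}\big\{\xi\in\Pi:\ \xi_i\in\omega^i_{v-1,v},\ \xi_j\in\omega^j_{vN}\big\}
\end{equation}
is called a \emph{staircase of type $l$}. If $\Omega$ is monotone, then $\Omega\cap[-R,R]^2$ is a limit in measure of staircases of type $3$.

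\subsection{A summary of previous results}
Lacey and Thiele \cite{LT} bounded the bilinear Hilbert transform for $p_1,p_2>1$ and $\frac23<p_3<\infty$. The weak type estimate at $p_3=\frac23$ was conjectured in \cite{DD}, and partial results were given there and in \cite{DT}. It was proved by Hu \cite{Hu}, and by Di Plinio \cite{DP1} for a class of multipliers singular along a line. The bilinear Hilbert transform itself turned out to be bounded for all $p_3>\frac12$, as shown by Alves and Grafakos \cite{AG1} and by Cao, Yang, Yuan and Zhao \cite{CYYZ}.

Estimates uniform in the direction of the line begin with Thiele \cite{Th}. Uraltsev and Warchalski \cite{UW} reached the open range $p_3>\frac23$ for positive slopes, and Di Plinio \cite{DP2} extended this to general symbols singular along a line. For half-planes, the sharp dependence on the slope and the uniform weak $L^1$ bound are in \cite{AG2}.

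Work on curved boundaries has mostly concerned the local $L^2$ range. See \cite{GL1} for the disc, \cite{DG} for a lacunary polygon, \cite{ST,Ci} for special convex curves and \cite{CHL} for nondegenerate Lipschitz curves. Grafakos and Li \cite{GL2} recently proved that the disc is of strong type exactly when $1<p_1,p_2,p_3<\infty$. They leave the weak type at $p_3=1$ undecided. Our subject is the range $p_3\le1$, and especially its endpoints.

\section{Main results}

Our first theorem is the estimate conjectured in \cite{DD}, with the line replaced by any monotone curve.

\begin{theorem}\label{thm1}
Let $p_1,p_2>1$ and $\frac1{p_1}+\frac1{p_2}=\frac32$. For every monotone region $\Omega$,
$$\|\T_\Omega(f_1,f_2)\|_{\frac23,\infty}\le C_{p_1}\|f_1\|_{p_1}\|f_2\|_{p_2}.$$
\end{theorem}

It follows from a restricted estimate, proved in Section \ref{sproofs}. From now on, implied constants do not depend on the staircase.

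\begin{proposition}\label{prop1}
Let $p_1,p_2$ be as in Theorem \ref{thm1} and let $\Omega$ be a staircase of type $3$. Let $F_1,F_2,G$ be bounded sets with $|G|=1$, and let $|f_\nu|\le\one_{F_\nu}$ for $\nu=1,2$. There is $G'\subset G$ with $|G'|\ge\frac12$ such that
$$|\Lambda_\Omega(f_1,f_2,f_3)|\lesssim|F_1|^{\frac1{p_1}}|F_2|^{\frac1{p_2}}\qquad\text{for all }|f_3|\le\one_{G'}.$$
\end{proposition}

\begin{proof}[Proof that Proposition \ref{prop1} implies Theorem \ref{thm1}]
By approximation and Fatou's lemma, we may assume that $\Omega$ is a staircase of type $3$ and that $f_1,f_2$ are bounded with compact support. Staircases form a dilation invariant class. Taking $G$ inside a level set and rescaling, we get
\begin{equation}\label{rwt}
\|\T_\Omega(h_1,h_2)\|_{\frac23,\infty}\lesssim|F_1|^{\frac1{p_1}}|F_2|^{\frac1{p_2}},\qquad|h_\nu|\le\one_{F_\nu}.
\end{equation}

We now use an interpolation device going back to Christ \cite{Ch}; compare \cite{DP1}. Write $f_\nu=\sum_{n\in\Z}f_{\nu,n}$, where $f_{\nu,n}$ is supported on a set of measure at most $2^n$ and is bounded by the value $f_\nu^*(2^n)$ of the decreasing rearrangement. The numbers $b_{\nu,n}=2^{n/p_\nu}f_\nu^*(2^n)$ have $\ell^{p_\nu}$ norm $O(\|f_\nu\|_{p_\nu})$. Using \eqref{rwt} at the two points $(\frac1{p_1}\pm\eps,\frac1{p_2}\mp\eps)$ gives
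$$\|\T_\Omega(f_{1,n},f_{2,n+m})\|_{\frac23,\infty}\lesssim2^{-\eps|m|}b_{1,n}b_{2,n+m}.$$
For $p<1$ one has $\|\sum u_n\|_{p,\infty}^p\lesssim\sum\|u_n\|_{p,\infty}^p$, see \cite{STW}. Take $p=\frac23$, sum in $n$ by H\"older's inequality, using $\frac2{3p_1}+\frac2{3p_2}=1$, and then sum in $m$.
\end{proof}

A convex set may have a tangent on which the output frequency is constant. This moves the endpoint to $p_3=1$.

\begin{theorem}\label{thm2}
Let $1<p<\infty$. For every convex set $\Omega\subset\R^2$,
$$\|\T_\Omega(f_1,f_2)\|_{1,\infty}\le C_p\|f_1\|_p\|f_2\|_{p'}.$$
\end{theorem}

\begin{proposition}\label{prop2}
Let $1<p_1,p_2<\infty$. Uniformly over staircases $\Omega$ of any type, $\T_\Omega$ maps $L^{p_1}\times L^{p_2}$ into $L^{1,\infty}$ if $p_3=1$, and into $L^{p_3}$ if $p_3>1$.
\end{proposition}

\begin{proof}[Proof that Proposition \ref{prop2} implies Theorem \ref{thm2}]
We may assume that $\Omega$ is compact with nonempty interior. Let $\omega_\nu$ be its projection to the $\nu$-th coordinate. The hexagon $\Pi\cap\prod\omega_\nu$ has multiplier $S_{-\omega_3}(S_{\omega_1}f_1\,S_{\omega_2}f_2)$, which satisfies the claimed bound.

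The complement of $\Omega$ in the hexagon consists of six corners, some possibly empty, one for each ordered pair $i\neq j$. The corner $(i,j)$ is cut off by a boundary arc going from a minimum of $\xi_i$ to a maximum of $\xi_j$. Both coordinates are nondecreasing along this arc. Each corner is therefore a limit in measure of staircases.
\end{proof}

These are the last estimates available for either class.

\begin{theorem}\label{thm3}
Let $1\le p_1,p_2\le\infty$.
\begin{enumerate}
\item[(i)] The operators $\T_\Omega$, with $\Omega$ monotone, are uniformly of weak type $(p_1,p_2,p_3)$ if and only if $1<p_1,p_2<\infty$ and $p_3\ge\frac23$. They are uniformly of strong type if and only if, in addition, $p_3>\frac23$.
\item[(ii)] The same holds for convex sets, with $1$ in place of $\frac23$.
\item[(iii)] Let $\Omega$ be the region above the graph of a smooth nondecreasing function which is not affine. For $1<p_1,p_2<\infty$, the operator $\T_\Omega$ is of weak type if and only if $p_3\ge\frac23$.
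\end{enumerate}
\end{theorem}

\begin{proof}
The bounds for $p_3>1$ come from Proposition \ref{prop2} and the approximations above. For monotone regions, bilinear real interpolation \cite{Ja} with Theorem \ref{thm1} gives the strong type for all $p_3>\frac23$.

The half-planes $\{\xi_1<0\}$ and $\{\xi_2>0\}$ exclude $p_1=\infty$ and $p_2=\infty$. The bilinear Hilbert transform excludes $p_1=1$ and $p_2=1$, by \cite[Section 23]{AG2}. The operator $S_{(0,\infty)}(f_1f_2)$ gives the remaining restrictions in (ii).

For (iii), put $\zeta=\xi_1+\xi_2$ and $u=\xi_2-\xi_1$. Then $\Omega=\{u>\psi(\zeta)\}$ with $\psi$ smooth. Choose a boundary point at which $\psi''\ne0$, and small nonnegative bump functions $\varphi_1,\varphi_2$ which are positive at its coordinates. Set
$$\widehat{f_1}(\xi)=\varphi_1(\xi)\e^{-2\pi iR\xi},\qquad\widehat{f_2}(\xi)=\varphi_2(\xi)\e^{2\pi iR\xi}.$$
The norms of $f_1,f_2$ do not depend on $R$. Integrating by parts in $u$, we see that $h=\T_\Omega(f_1,f_2)$ satisfies $\widehat h=R^{-1}\e^{2\pi iR\psi}b_R$. Here the $b_R$ are supported in a fixed small interval and have a nonzero limit in $C^1$ as $R\to\infty$. Thus $\|h\|_2\sim R^{-1}$, while $\|h\|_\infty\lesssim R^{-3/2}$ by van der Corput's lemma. For $p<2$ we have $\|h\|_2^2\lesssim\|h\|_{p,\infty}^p\|h\|_\infty^{2-p}$. Hence $\|h\|_{p,\infty}\gtrsim R^{\frac1p-\frac32}$, which is unbounded if $p<\frac23$.

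It remains to exclude the uniform strong type at $p_3=\frac23$. Fix a Schwartz function $f$ with $\widehat f=1$ on $[0,1]$. Divide $[0,1]$ into $n$ equal parts, and the $k$-th part into $4^k$ equal intervals $\omega$. For any signs, $\sum\pm\one_{\omega\times\omega}$ is almost everywhere the difference of the indicators of two monotone regions. For $\frac14n4^k<x<\frac12n4^k$,
$$\Big(\sum_\omega|S_\omega f(x)|^4\Big)^{1/2}\gtrsim2^k(n4^k)^{-2}.$$
By Khintchine's inequality, $\int|\sum\pm(S_\omega f)^2|^{2/3}\gtrsim n^{2/3}$ for some choice of signs.
\end{proof}

The only result of time-frequency analysis that we quote in proving the two propositions is the variation norm Carleson theorem. Let $\V^rf(x)$ be the supremum of $(\sum_\omega|S_\omega f(x)|^r)^{1/r}$ over finite families of disjoint bounded open intervals. By \cite[Theorem 1.2]{OSTTW}, for $2<r<\infty$,
\begin{equation}\label{var}
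\|\V^rf\|_p\lesssim\|f\|_p\quad(r'<p<\infty),\qquad\qquad\|\V^rf\|_{r',\infty}\lesssim\|f\|_{r',1}.
\end{equation}

Here is the plan. Every triangulation of the polygon $P_0\dots P_N$ cuts the staircase into rectangles. At a given point $x$ there is a triangulation for which the resulting terms can be summed absolutely, as in Young's theory of integration \cite{Yo}. We let the triangulation depend on the position and on the spatial scale. Changing it creates only terms whose frequencies miss $\Pi$, and these are paid for by counting disjoint tiles of $f_1,f_2,f_3$ separately. Variation norms were applied to iterated Fourier integrals in \cite{OSTTW,DMT}, and separate selections for the three functions also appear in \cite{GL2}.

\section{Analysis and combinatorics of staircases}

\subsection{Triangulations}
Fix the staircase \eqref{stair} and bounded compactly supported functions $f_\nu$. For $0\le a<v<b\le N$ set
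$$g_{avb}=S_{\omega^i_{av}}f_i\cdot S_{\omega^j_{vb}}f_j\cdot S_{\omega^l_{ab}}f_l\in L^1(\R).$$
On $\Pi$, the first two frequency restrictions imply the third. So if $\Lambda_{ab}$ is the form of the staircase generated by $P_a,\dots,P_b$, then
\begin{equation}\label{split}
\Lambda_{ab}=\Lambda_{av}+\Lambda_{vb}+\int g_{avb}.
\end{equation}
For any array $\gamma=(\gamma_{avb})$ and $a<v<w<b$, put
$$\delta\gamma_{avwb}=\gamma_{avb}+\gamma_{vwb}-\gamma_{avw}-\gamma_{awb}.$$
This is the difference between the two triangulations of a quadrilateral. Expanding the products,
\begin{equation}\label{flip}
\delta g_{avwb}=S_{\omega^i_{av}}f_i\,S_{\omega^j_{vw}}f_j\,S_{\omega^l_{wb}}f_l-S_{\omega^i_{vw}}f_i\,S_{\omega^j_{wb}}f_j\,S_{\omega^l_{av}}f_l.
\end{equation}
The sum $\xi_1+\xi_2+\xi_3$ is negative on the frequency box of the first term and positive on that of the second. Both boxes therefore miss $\Pi$.

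Given weights $t_v>0$ for $0<v<N$, write $t_{ab}=\sum_{a<v<b}t_v$. Define recursively
$$\Gamma^t_{a,a+1}=0,\qquad\Gamma^t_{ab}=\sum_{a<v<b}\frac{t_v}{t_{ab}}\big(\gamma_{avb}+\Gamma^t_{av}+\Gamma^t_{vb}\big),\qquad\Gamma^t(\gamma)=\Gamma^t_{0N}.$$
Thus $\Gamma^t(\gamma)$ is the expected sum of $\gamma$ over a random triangulation. It is linear in $\gamma$, with coefficients in $[0,1]$. If some weights vanish, we define it as the limit of the bounded rational function $\Gamma^{t+\eps}(\gamma)$ as $\eps\downarrow0$. By \eqref{split}, for every $t$,
\begin{equation}\label{total}
\int\Gamma^t(g(y))\,\d y=\Lambda_\Omega(f_1,f_2,f_3).
\end{equation}

\subsection{A sewing lemma}
Fix $0<\beta<\frac12$ and put
$$[s]=\min\{s,s^{-1}\},\qquad\phi(s)=s[s]^\beta.$$
The first part of the next lemma is in the spirit of \cite{Yo,Gu}. The second part needs no bound on $\gamma$ itself.

\begin{lemma}\label{sew}
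Let $t,t'$ be nonnegative weights.
\begin{enumerate}
\item[(i)] If $|\gamma_{avb}|\le\phi(t_{ab})$ for all indices, then $|\Gamma^t(\gamma)|\lesssim_\beta\|t\|_{\ell^1}$.
\item[(ii)] If $|\delta\gamma_{avwb}|\le\min\{\phi(t_{ab}),\phi(t'_{ab})\}$ for all indices, then
$$|\Gamma^t(\gamma)-\Gamma^{t'}(\gamma)|\lesssim_\beta\|t-t'\|_{\ell^1}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the weights are positive. If $w$ is chosen with probability $t_w/t_{ab}$, then $\max\{t_{aw},t_{wb}\}\le\frac34t_{ab}$ with probability at least $\frac12$. Hence, for nondecreasing $\Psi$,
\begin{equation}\label{shrink}
\sum_{a<w<b}\frac{t_w}{t_{ab}}\Psi(\max\{t_{aw},t_{wb}\})\le\tfrac12\Psi(t_{ab})+\tfrac12\Psi(\tfrac34t_{ab}).
\end{equation}

Let $\kappa$ be a further system of nonnegative weights. Suppose that $u_{a,a+1}=0$ and
\begin{equation}\label{rec}
|u_{ab}|\le\kappa_{ab}[t_{ab}]^\beta+\sum_{a<w<b}\frac{t_w}{t_{ab}}\big(|u_{aw}|+|u_{wb}|\big).
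\end{equation}
The function $\Psi(s)=\int_0^s[z]^\beta\frac{\d z}z$ is bounded, and $\Psi(s)-\Psi(\frac34s)\gtrsim[s]^\beta$. Since $\kappa_{aw}+\kappa_{wb}\le\kappa_{ab}$, induction on $b-a$ and \eqref{shrink} give $|u_{ab}|\le C\kappa_{ab}\Psi(t_{ab})$. In particular $|u_{0N}|\lesssim\|\kappa\|_{\ell^1}$. The choice $u=\Gamma^t$, $\kappa=t$ proves (i).

For (ii), we compare both weights with $\max\{t,t'\}$, and so may assume that $\kappa=t'-t\ge0$. Put
$$D_{avb}=\gamma_{avb}+\Gamma^t_{av}+\Gamma^t_{vb}-\Gamma^t_{ab}.$$
Then $\delta D=\delta\gamma$ and $\sum_vt_vD_{avb}=0$. The first identity says that
$$D_{avb}-D_{awb}=\begin{cases}\phantom{-}\delta\gamma_{avwb}+D_{avw}-D_{vwb},&w>v,\\-\delta\gamma_{awvb}+D_{wvb}-D_{awv},&w<v.\end{cases}$$
Multiply by $t_w/t_{ab}$ and sum in $w$. By the second identity, the terms $D_{awb}$, $D_{vwb}$ and $D_{awv}$ each sum to zero. Therefore
$$|D_{avb}|\le\phi(t_{ab})+\sum_{v<w<b}\frac{t_w}{t_{ab}}|D_{avw}|+\sum_{a<w<v}\frac{t_w}{t_{ab}}|D_{wvb}|.$$
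As $\phi(\frac34s)\le(\frac34)^{1/2}\phi(s)$, induction and \eqref{shrink} yield $|D_{avb}|\lesssim\phi(t_{ab})$.

Finally, $u=\Gamma^{t'}-\Gamma^t$ satisfies
$$u_{ab}=\sum_v\frac{\kappa_v}{t'_{ab}}D_{avb}+\sum_v\frac{t'_v}{t'_{ab}}(u_{av}+u_{vb}).$$
A constant multiple of $u$ thus obeys \eqref{rec} with $t'$ in place of $t$, and (ii) follows.
\end{proof}

\section{Tiles, controls and the main estimate}

\subsection{Controls}
Fix $K>2$, and a small $\eps_0>0$ depending on $K$. A \emph{tile} is a rectangle $I\times\omega$, where $I\in\D$ and $\omega$ is any open interval with $\eps_0/2<|I||\omega|\le\eps_0$. A \emph{gauge} is an increasing bijection $\Phi$ of $[0,\infty)$ such that $\Phi(zs)\le z\Phi(s)$ for $z\ge1$.

A family $(\mu_I)_{I\in\D}$ of positive measures on $\R$ is a \emph{$\Phi$-control} for $f$ if for every tile $I\times\omega$ there is $I'\in\D$ with
\begin{equation}\label{control}
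|I'|\ge|I|,\qquad I\subset3I',\qquad\inf_I|S_\omega f|\le2\Phi(\mu_{I'}(\omega)).
\end{equation}

For $f$ bounded and compactly supported, one obtains a control as follows. For $\lambda\in2^\Z$, call a tile \emph{$\lambda$-large} if $\inf_I|S_\omega f|>\lambda$. Such tiles have $|I|\le\|f\|_1/\lambda$. Going through $\D$ by decreasing length, choose over each $I$ a maximal family of $\lambda$-large tiles disjoint from each other and from those already chosen. Let $\mathbf R_\lambda(f)$ be the collection of chosen tiles. For each $\lambda$ and each $I\times\omega\in\mathbf R_\lambda(f)$, give $\mu_I$ an atom of mass $\Phi^{-1}(\lambda)$ at the midpoint and at both endpoints of $\omega$.

Every $\lambda$-large tile $I\times\omega$ meets a chosen tile $I'\times\omega'$ with $I'\supset I$. Since $|\omega|>|\omega'|/2$, the interval $\omega$ contains one of the three atoms. Taking $\lambda<\inf_I|S_\omega f|\le2\lambda$, we get \eqref{control} with $I'\supset I$. We call this the \emph{standard} $\Phi$-control.

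Let $\N_\lambda f(x)$ be the largest number of disjoint bounded open intervals with $|S_\omega f(x)|>\lambda$. The chosen tiles are disjoint, so
\begin{equation}\label{count}
\sum_{I\times\omega\in\mathbf R_\lambda(f)}\one_I\le\N_\lambda f\le(\V^rf/\lambda)^r.
\end{equation}

To any control we associate the measures
$$\tau_{x,k}=\sum_{|I|\ge2^k}\varpi_I(x)\mu_I,\qquad\varpi_I(x)=\Big(1+\frac{|x-c(I)|}{|I|}\Big)^{-K}.$$

\begin{lemma}\label{point}
For all $x,y\in\R$, $k\in\Z$ and all bounded open intervals $\omega$,
$$|S_\omega f(y)|\lesssim(1+2^k|\omega|)\,(1+2^{-k}|y-x|)^K\,\Phi(\tau_{x,k}(\omega)).$$
\end{lemma}

\begin{proof}
After subdividing $\omega$, we may assume that $|\omega|\le\eps_02^{-k}$. Let $u$ be the maximum over $y$ of $|S_\omega f(y)|(1+|\omega||y-x|)^{-K}$. Suppose it is attained at $y_0$, and put $z=(1+|\omega||y_0-x|)^K$.

The function $F(y)=\e^{-2\pi ic(\omega)y}S_\omega f(y)$ is reproduced by a Schwartz kernel at scale $1/|\omega|$. Hence $|F'(y)|\le C_K|\omega|uz$ for $|y-y_0|\le1/|\omega|$. Let $I\times\omega$ be the tile with $y_0\in I$; then $|I|\ge2^k$. If $\eps_0$ is small enough, $|F|\ge uz/2$ on $I$. The interval $I'$ in \eqref{control} has $\varpi_{I'}(x)\gtrsim1/z$. Thus
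$$uz\lesssim\Phi(\mu_{I'}(\omega))\le\Phi(Cz\,\tau_{x,k}(\omega))\lesssim z\,\Phi(\tau_{x,k}(\omega)),$$
and the lemma follows.
\end{proof}

A \emph{bump at $(x,k)$} is a smooth function $\chi$ supported in $\{|y-x|\le2^{k+3}\}$ with $|\chi^{(n)}|\lesssim_n2^{-kn}$ for all $n\ge0$. In the rest of this section, each $f_\nu$ has a $\Phi_\nu$-control $\mu^\nu$, with associated measures $\tau^\nu_{x,k}$.

\begin{lemma}\label{box}
Let $\omega_1\times\omega_2\times\omega_3$ be an open box, possibly unbounded, which misses $\Pi$. Let $z$ be its corner nearest to $\Pi$, and set $\omega_{\nu,n}=\{\xi\in\omega_\nu:|\xi-z_\nu|<2^{n-k}\}$. For every bump $\chi$ at $(x,k)$,
$$\Big|\int\chi\prod_\nu S_{\omega_\nu}f_\nu\Big|\lesssim2^k\sum_{n\ge0}8^{-n}\prod_\nu\Phi_\nu\big(\tau^\nu_{x,k}(\omega_{\nu,n})\big).$$
\end{lemma}

\begin{proof}
Write $\chi=\sum_{n\ge0}\chi_n$, where $\widehat{\chi_n}$ is supported in $(-2^{n-k},2^{n-k})$ and
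$$|\chi_n(y)|\lesssim64^{-n}(1+2^{-k}|y-x|)^{-3K-2}.$$
On the box we have $|\xi_1+\xi_2+\xi_3|\ge\sum_\nu|\xi_\nu-z_\nu|$. In the integral against $\chi_n$ we may therefore replace each $\omega_\nu$ by $\omega_{\nu,n}$. Now apply Lemma \ref{point} to the three factors.
\end{proof}

Let $\widetilde\tau_{x,k}$ be the convolution of $\tau_{x,k}$ with $2^k(1+2^k|\xi|)^{-2}$. Its total mass is twice that of $\tau_{x,k}$. If $|\omega|\ge2^{-k}$ and $\omega'$ lies in the $2^{n-k}$-neighborhood of $\omega$, with $n\ge0$, then
\begin{equation}\label{smear}
\tau_{x,k}(\omega')\lesssim4^n\,\widetilde\tau_{x,k}(\omega).
\end{equation}

\subsection{The main estimate}
The next lemma bounds the form by quantities which do not involve the staircase.

\begin{lemma}\label{main}
Let $\Omega$ be a staircase, and let the $f_\nu$ be nonzero, bounded and compactly supported.
\begin{enumerate}
\item[(a)] Suppose that $\Omega$ has type $3$, that $\Phi_1\Phi_2\Phi_3\le L\phi$, and that $f_3$ vanishes outside a closed set $E$. Then
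$$|\Lambda_\Omega(f_1,f_2,f_3)|\lesssim L\sum_\nu\sum_{I\in\D}|I|\,\|\mu^\nu_I\|\Big(1+\frac{\dist(I,E)}{|I|}\Big)^{1-K}.$$
\item[(b)] Suppose that $\Phi_\nu(s)=s^{1/\rho_\nu}$, where $\rho_\nu>2$ and $\sum1/\rho_\nu=1+\beta$. Then
$$|\Lambda_\Omega(f_1,f_2,f_3)|\lesssim\int A_1A_2A_3,\qquad A_\nu=\Big(\sum_{I\in\D}\|\mu^\nu_I\|\varpi_I\Big)^{1/\rho_\nu}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We treat both cases together, with $E=\R$ in case (b). We may assume that the right hand side is finite.

\smallskip\noindent\textsc{Step 1: the weights.} Set
$$m^\nu_k=\sum_{|I|=2^k}\|\mu_I^\nu\|\varpi_I,\qquad W^\nu_k=\sum_{n\ge k}m^\nu_n,\qquad Y^\nu_k=\sum_{n\ge k}2^{k-n}m^\nu_n.$$
The mass $W^\nu_k(x)=\|\tau^\nu_{x,k}\|$ is positive by Lemma \ref{point}. It is finite for some $x$, hence for all $x$. In case (a) let $Z^\nu_k=1$ and $B_k=L$. In case (b) let $Z_k^\nu=W_k^\nu$ and $B_k=\prod_\nu(W^\nu_k)^{1/\rho_\nu}$. Define
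$$t_v(x,k)=\sum_\nu\frac{\tau^\nu_{x,k}(\omega^\nu_{v-1,v+1})}{Z^\nu_k(x)},\qquad\Theta_{x,k}(y)=\Gamma^{t(x,k)}(g(y)).$$

If $b\ge a+2$, the intervals $\omega^\nu_{v-1,v+1}$ with $a<v<b$ cover $\omega^\nu_{ab}$ with overlap at most two. Hence
\begin{equation}\label{prod}
\prod_\nu\Phi_\nu\big(\tau^\nu_{x,k}(\omega^\nu_{ab})\big)\le B_k(x)\,\phi(t_{ab}(x,k)),\qquad\|t(x,k)\|_{\ell^1}\le2\sum_\nu\frac{W^\nu_k(x)}{Z_k^\nu(x)}.
\end{equation}
In case (b) we have used that $\min\{1,s\}^{1+\beta}\le\phi(s)$.

Let $|x-x'|\le2^{k+2}$. For $|I|\ge2^k$ we have $|\varpi_I(x)-\varpi_I(x')|\lesssim2^k|I|^{-1}\varpi_I(x)$. It follows that $\|\tau^\nu_{x,k}-\tau^\nu_{x',k+1}\|\lesssim Y^\nu_k(x)$, and so
\begin{equation}\label{lip}
\|t(x,k)-t(x',k+1)\|_{\ell^1}\lesssim\sum_\nu\frac{Y^\nu_k(x)}{Z^\nu_k(x)},\qquad B_{k+1}(x')\lesssim B_k(x).
\end{equation}

\smallskip\noindent\textsc{Step 2: local estimates.} Let $\chi$ be a bump at $(x,k)$ and put $\gamma=\int\chi g$. By \eqref{flip}, Lemma \ref{box} and \eqref{prod},
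\begin{equation}\label{dgamma}
|\delta\gamma_{avwb}|\lesssim2^kB_k(x)\,\phi(t_{ab}(x,k)).
\end{equation}
Since $\chi$ is also a bump at $(x',k+1)$, the same holds with the weights $t(x',k+1)$. Lemma \ref{sew}(ii) and \eqref{lip} give
\begin{equation}\label{loc1}
\Big|\int\chi\,(\Theta_{x,k}-\Theta_{x',k+1})\Big|\lesssim2^kB_k(x)\sum_\nu\frac{Y^\nu_k(x)}{Z^\nu_k(x)}.
\end{equation}

We claim that also
\begin{equation}\label{loc2}
\Big|\int\chi\,\Theta_{x,k}\Big|\lesssim2^kB_k(x)\sum_\nu\frac{W^\nu_k(x)}{Z^\nu_k(x)},
\end{equation}
provided that $2^k|\omega^l_{0N}|\le1$, or that we are in case (a) and $\chi=0$ on $E$.

Of the three intervals in $g_{avb}$, the longest is $\omega^l_{ab}$. So if $2^k|\omega^l_{ab}|\le1$, Lemma \ref{point} gives $|\gamma_{avb}|\lesssim2^kB_k(x)\phi(t_{ab})$, where $t=t(x,k)$. Together with Lemma \ref{sew}(i), this settles the first situation.

In the second situation $l=3$ and $\chi f_3=0$. When $2^k|\omega^3_{ab}|>1$, we replace $S_{\omega^3_{ab}}f_3$ in $\gamma_{avb}$ by minus the sum of the projections to the two complementary half-lines. The two resulting boxes miss $\Pi$. Lemma \ref{box}, \eqref{smear} and the inequality $\Phi_3(4^ns)\le4^n\Phi_3(s)$ then show that
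$$|\gamma_{avb}|\lesssim2^kL\,\phi(\tilde t_{ab}),\qquad\tilde t_v=t_v+\widetilde\tau^3_{x,k}(\omega^3_{v-1,v+1}).$$
As $\tilde t\ge t$, this bound holds for all indices. We estimate $\Gamma^{\tilde t}(\gamma)$ by Lemma \ref{sew}(i), and $\Gamma^t(\gamma)-\Gamma^{\tilde t}(\gamma)$ by \eqref{dgamma} and Lemma \ref{sew}(ii). This proves \eqref{loc2}.

\smallskip\noindent\textsc{Step 3: summation over scales.} Let $\varphi\ge0$ be smooth, supported in $[-1,1]$ and of integral one. Put
$$\varphi_k=2^{-k}\varphi(2^{-k}\cdot),\qquad d(x)=\dist(x,E),\qquad\eta_k=\varphi_k*\one_{\{d\le4\cdot2^k\}}.$$
Then $\eta_k=1$ where $d\le3\cdot2^k$, and $\eta_k=0$ where $d>5\cdot2^k$. Consider
$$X_k=\iint\eta_k(y)\varphi_k(y-x)\Theta_{x,k}(y)\,\d y\,\d x.$$
We have $|\Theta_{x,k}|\le\sum|g_{avb}|\in L^1$. By \eqref{total},
$$X_k-\Lambda_\Omega(f_1,f_2,f_3)=\iint\big(\eta_k(y)\varphi_k(y-x)-\varphi_k(-x)\big)\Theta_{x,k}(y)\,\d x\,\d y,$$
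which tends to zero as $k\to\infty$ by dominated convergence in $y$. Moreover,
\begin{align*}
X_k-X_{k+1}={}&\iiint\eta_k(y)\varphi_k(y-x)\varphi_{k+1}(y-x')\,(\Theta_{x,k}-\Theta_{x',k+1})(y)\,\d y\,\d x'\,\d x\\
&+\iint(\eta_k-\eta_{k+1})(y)\,\varphi_{k+1}(y-x')\,\Theta_{x',k+1}(y)\,\d y\,\d x'.
\end{align*}

In the first term $d(x)\le6\cdot2^k$ and $|x-x'|\le2^{k+2}$, and we apply \eqref{loc1}. The second term occurs only in case (a). Its cutoff vanishes on $E$, so \eqref{loc2} applies. It also requires $2^k\le d(x')\le6\cdot2^{k+1}$, which holds for at most four values of $k$. Finally, \eqref{loc2} bounds $X_k$ itself when $k$ is very negative. With $\mathcal K(x)=\{k:d(x)\le6\cdot2^k\}$, we obtain
$$|\Lambda_\Omega(f_1,f_2,f_3)|\lesssim\sum_\nu\int\bigg(\sum_{k\in\mathcal K(x)}\frac{B_kY^\nu_k}{Z^\nu_k}+\sup_{k\in\mathcal K(x)}\frac{B_kW^\nu_k}{Z^\nu_k}\bigg)\d x.$$

In case (a) the integrand is at most $3L\sum_{k\in\mathcal K(x)}m^\nu_k(x)$. Integrating each $\varpi_I$ over $\{d\le6|I|\}$ gives the result.

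In case (b) we have $(W^\nu_k)^{1/\rho_\nu}\le A_\nu$. Dropping the index $\nu$, and using that $W_k$ is nonincreasing in $k$,
$$\sum_kW_k^{\frac1\rho-1}Y_k\le2\sum_nW_n^{\frac1\rho-1}(W_n-W_{n+1})\le2\rho A.$$
The integrand is therefore $O(A_1A_2A_3)$.
\end{proof}

\section{Sizes, trees and the number of jumps}

When $p_3=\frac23$ we can afford no loss in counting the tiles of $f_3$, and \eqref{var} is not available for $r=2$. We prove the following substitute. The argument combines a variant of the tree selection in \cite{LT3} with a chaining argument in the spirit of Carleson \cite{Ca}.

\begin{lemma}\label{jump}
For $f\in L^2(\R)$ and $\lambda>0$ we have $\int\N_\lambda f\lesssim\lambda^{-2}\|f\|_2^2$.
\end{lemma}

Normalize $\|f\|_2=1$. By monotone convergence it suffices to count intervals inside $[-R,R]$, with a bound independent of $R$. In this section all dyadic intervals have length at least $1/R$.

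\subsection{Selection of trees}
For $I\in\D$ and $c\in\R$, consider the functions $\psi$ with $\widehat\psi(\xi)=\Psi(|I|(\xi-c))$, where $\|\Psi\|_{C^4}\le1$ and $\Psi$ is supported in $[1,20]$. Let $\size(I,c)$ be the supremum of $|f*\psi(x)|$ over these $\psi$ and over $x\in3I$. Define $\size'(I,c)$ in the same way, with $[2,20]$ in place of $[1,20]$.

Let $\mathcal T$ be a collection of pairs $(J,c')\in\D\times\R$, called \emph{tops}. We say that $I$ is \emph{$\mathcal T$-free for $c$} if no top satisfies $I\subset J$ and $c\le c'\le c+21/|I|$.

\begin{lemma}\label{sizelemma}
For $\sigma>0$ there is a finite collection $\mathcal T$ of tops with $\sum_{(J,c)\in\mathcal T}|J|\lesssim\sigma^{-2}$ such that, for all $J\in\D$ and $|c|\le R$,
\begin{equation}\label{carl}
\sum_{\substack{I\subset J\\ I\ \mathcal T\text{-free for }c}}\size'(I,c)^2|I|\le\sigma^2|J|.
\end{equation}
\end{lemma}

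\begin{proof}
We select the tops one at a time. Call $(I,c)$ \emph{blocked} if some top $(J',c')$ selected so far has $I\subset J'$ and $c\le c'\le c+20/|I|$. The \emph{tree} of $(J,c)$ consists of the currently unblocked pairs $P=(I,c)$ with $I\subset J$. Write $s_P=\min\{\size(I,c),\sigma\}$ and $I_P=I$.

A pair $(J,c)$ with $c\in|J|^{-1}\Z$ and $|c|\le2R$ is a \emph{candidate} if its tree satisfies $\sum s_P^2|I_P|\ge\sigma^2|J|$. By Bessel's inequality for a fixed $c$, candidates have $|J|\lesssim\sigma^{-2}$, so only finitely many $c$ occur. Select a candidate with the largest $c$, together with its tree, and repeat. The selected frequencies are nonincreasing.

After finitely many steps, let $\mathcal E=\sum s_P^2|I_P|$, summed over all selected trees. Then $\sigma^2\sum|J|\le\mathcal E$. We claim that $\mathcal E\lesssim1$. For each selected $P=(I,c)$ choose $\psi_P$ with Fourier support in $c+[1,20]/|I|$ such that
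$$\langle f,\psi_P\rangle\ge s_P/2,\qquad|\psi_P(y)|\lesssim|I|^{-1}(1+\dist(y,I)/|I|)^{-4}.$$
With $u=\sum s_P|I_P|\psi_P$ we have $\mathcal E\le2\|u\|_2$. It is enough to prove that $\|u\|_2^2\lesssim\mathcal E$.

For fixed $I$, the selected pairs $(I,c)$ have frequencies more than $20/|I|$ apart. By Schur's test, pairs whose scales differ by a factor at most $16$ contribute $O(\mathcal E)$ to $\|u\|_2^2$.

Now fix $P=(I,c)$ in the tree of $(J,c)$. Consider the selected $P'=(I',c')$ with $32|I'|\le|I|$ and $\langle\psi_P,\psi_{P'}\rangle\ne0$. They satisfy
$$c'<c'+1/|I'|-20/|I|\le c\le c'+20/|I'|.$$
So $(J,c)$ was selected before $P'$. As $P'$ was not blocked, $I'\cap J=\emptyset$. If $(I'',c'')$ is another such pair and $32|I''|\le|I'|$, the same inequalities give $c''<c'\le c''+20/|I''|$. This forces $I''\cap I'=\emptyset$ for the same reason. The intervals $I'$ thus lie outside $J$ and have bounded overlap. All these terms together contribute at most a constant times
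$$\sigma^2\sum_{(J,c)}\sum_{I\subset J}\int_{\R\setminus J}\Big(1+\frac{\dist(y,I)}{|I|}\Big)^{-4}\d y\lesssim\sigma^2\sum_{(J,c)}|J|\le\mathcal E.$$
This proves the claim. Since $|J|\ge1/R$, the selection stops.

To verify \eqref{carl}, round $c$ up to $\bar c\in|J|^{-1}\Z$. If $I\subset J$ is free for $c$, then $(I,\bar c)$ is unblocked and $\size'(I,c)\le\size(I,\bar c)$. No candidate remains, so the case $J=I$ shows that $\size'(I,c)<\sigma$ for every free $I$. For general $J$ we then have $\size'(I,c)\le s_{(I,\bar c)}$, and \eqref{carl} follows.
\end{proof}

\subsection{A single tree estimate}
Let $H(x,c)=\int_0^c\widehat f(\xi)\e^{2\pi ix\xi}\,\d\xi$. Fix a smooth $\vartheta$ of integral one supported in $[4,5]$, and set
$$H_k(x,c)=\int H(x,c+2^{-k}z)\vartheta(z)\,\d z.$$
Then $H_k\to H$ pointwise as $k\to\infty$. If $|I|=2^k$, $x\in3I$ and $c\le c'\le c+8\cdot2^{-k}$, then
\begin{equation}\label{step}
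|H_k(x,c)-H_{k+1}(x,c)|+|H_k(x,c')-H_k(x,c)|\lesssim\size'(I,c).
\end{equation}

For fixed $c$, the difference $H_k-H_{k+1}$ is obtained from $f$ by a smooth multiplier supported in $c+2^{-k}[2,5]$. We can therefore write
$$\e^{-2\pi icx}(H_k-H_{k+1})(x,c)=2^ku_k'(x),$$
where $|u_k^{(n)}|\lesssim2^{-kn}\size'(I,c)$ on $3I$ for $n\le2$. Let $(\chi_I)_{|I|=2^k}$ be a smooth partition of unity adapted to the intervals $3I$, and put $\alpha_I=2^k(\chi_Iu_k)'$. These functions add up to $2^ku_k'$. Each is supported in $3I$, has mean zero, and satisfies $|\alpha_I|+|I||\alpha_I'|\lesssim\size'(I,c)$.

Let $\mathcal T$ be as in Lemma \ref{sizelemma}, let $J\in\D$ and let $|c|\le R$. Define
$$U_{J,c}=\sup_{2^k\le2^{k'}\le|J|}\Big|\sum_{\substack{I\subset5J,\ 2^k\le|I|\le2^{k'}\\I\ \mathcal T\text{-free for }c}}\alpha_I\Big|.$$
By \eqref{carl} and almost orthogonality, the sum over all scales up to $|J|$ has BMO norm $O(\sigma)$ and $L^2$ norm $O(\sigma|J|^{1/2})$. Its part with $|I|\ge2^k$ differs by $O(\sigma)$ from its dyadic averages at scale $2^k$. The John--Nirenberg inequality and the maximal theorem give
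\begin{equation}\label{tree}
\int U_{J,c}^6\lesssim\sigma^6|J|.
\end{equation}

\subsection{Proof of Lemma \ref{jump}}
For $m\ge0$, let $\mathcal T_m$ be given by Lemma \ref{sizelemma} with $\sigma=2^{-m}\lambda$. For $(J,c)\in\mathcal T_{m+1}$ with $|c|\le R$, form $U_{J,c}$ relative to $\mathcal T_m$. Let $\mathcal Z(x)$ consist of the frequencies $c$ of
\begin{itemize}
\item[$\cdot$] the tops $(J,c)\in\mathcal T_0$ with $x\in3J$;
\item[$\cdot$] the tops $(J,c)\in\mathcal T_{m+1}$ with $|c|\le R$ and $U_{J,c}(x)>2^{-m/2}\lambda$, for all $m\ge0$.
\end{itemize}
By \eqref{tree},
$$\int\#\mathcal Z(x)\,\d x\lesssim\lambda^{-2}\sum_{m\ge0}4^m2^{-3m}\lesssim\lambda^{-2}.$$

Fix $x$ and an interval $[a_0,b_0]\subset[-R,R]$ disjoint from $\mathcal Z(x)$. Choose $k_0$ with $100\le2^{k_0}(b_0-a_0)<200$, and let $a$ lie in the left half of the interval. Let $k_m$ be the least $k\ge k_0$ for which no top $(J,c)\in\mathcal T_0\cup\dots\cup\mathcal T_m$ satisfies
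\begin{equation}\label{near}
x\in3J,\qquad|J|\ge2^k,\qquad a\le c\le a+32\cdot2^{-k}.
\end{equation}
This is consistent for $m=0$, and $k_m$ is nondecreasing. If $k\ge k_m$, every $I$ with $|I|=2^k$ and $x\in3I$ is $\mathcal T_m$-free for all frequencies in $[a,a+8\cdot2^{-k}]$.

Suppose that $k_{m+1}>k_m$. Then some $(J,c)\in\mathcal T_{m+1}$ satisfies \eqref{near} with $k=k_{m+1}-1$. Its frequency lies in $[a_0,b_0]$, so $U_{J,c}(x)\le2^{-m/2}\lambda$. On the scales $k_m\le k\le k_{m+1}-3$ we have $c-a\le8\cdot2^{-k}$. Over these scales the increment of $H_k(x,c)$ is at most $U_{J,c}(x)$, and by \eqref{step} we have $H_k(x,a)=H_k(x,c)+O(2^{-m}\lambda)$. At most three steps remain, and we bound them by \eqref{step}. Hence
$$|H_{k_m}(x,a)-H_{k_{m+1}}(x,a)|\lesssim2^{-m/2}\lambda.$$

If $k_m$ is eventually constant, then \eqref{step} shows that $H_k(x,a)$ is constant from that scale on. So in every case $|H(x,a)-H_{k_0}(x,a)|\lesssim\lambda$. By \eqref{step} again, $H_{k_0}(x,\cdot)$ varies by $O(\lambda)$ on the left half of $[a_0,b_0]$. The same is then true of $H(x,\cdot)$.

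The argument applied to $\bar f$ treats the right half, after enlarging $\mathcal Z(x)$ by a set obeying the same bound. Consequently the closure of every $\omega\subset[-R,R]$ with $|S_\omega f(x)|>C\lambda$ meets $\mathcal Z(x)$. There are at most $2\,\#\mathcal Z(x)$ disjoint such intervals, and the lemma follows. \qed

\section{Proofs of Propositions \ref{prop1} and \ref{prop2}}\label{sproofs}

\subsection{Exceptional sets}
We begin with Proposition \ref{prop1}. Note that $p_1',p_2'>2$ and $\frac1{p_1'}+\frac1{p_2'}=\frac12$. Choose $0<\beta<1/p_2'$ so small that the exponents $r_\pm$ given by $1/r_\pm=1/p_1'\pm4\beta$ lie in $(2,\infty)$. Take $K>1+\max\{r_-,p_2'\}$.

Let $E$ be the closed set on which
$$\M\V^rf_\nu\le C|F_\nu|^{1/r'}\qquad\text{for }(\nu,r)=(1,r_+),\ (1,r_-),\ (2,p_2').$$
The operator $\M$ is bounded on $L^{r',\infty}$. By \eqref{var}, $|\R\setminus E|\le\frac12$ if $C$ is large. Put $G'=G\cap E$, let $|f_3|\le\one_{G'}$, and define
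$$\mathcal N_\nu(\lambda)=\sum_{I\times\omega\in\mathbf R_\lambda(f_\nu)}|I|\Big(1+\frac{\dist(I,E)}{|I|}\Big)^{1-K}.$$

Let $(\nu,r)$ be one of the three pairs above. If $1+\dist(I,E)/|I|\sim2^n$, then $\V^rf_\nu\le h_n:=C'2^n|F_\nu|^{1/r'}$ on at least half of $I$. By \eqref{count} and \eqref{var}, the lengths $|I|$ of these tiles add up to at most
$$2\lambda^{-r}\int_{\{\V^rf_\nu\le h_n\}}(\V^rf_\nu)^r\lesssim\lambda^{-r}h_n^{r-r'}|F_\nu|\lesssim2^{nr}\lambda^{-r}|F_\nu|^{r-1}.$$
We sum in $n$, and for $f_3$ we use \eqref{count} and Lemma \ref{jump}. The result is
\begin{equation}\label{counts}
\mathcal N_\nu(\lambda)\lesssim\lambda^{-r}|F_\nu|^{r-1}\quad(\nu=1,2),\qquad\mathcal N_3(\lambda)\lesssim\lambda^{-2}.
\end{equation}

\subsection{Proof of Proposition \ref{prop1}}
Consider the gauges
$$\lambda_1(s)=|F_1|\,s^{\frac1{p_1'}}[s]^{4\beta},\qquad\lambda_2(s)=|F_2|^{\frac1{p_2}}(|F_1|s)^{\frac1{p_2'}},\qquad\lambda_3(s)=(|F_1|s)^{\frac12}.$$
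They are chosen so that \eqref{counts} gives
\begin{equation}\label{counts2}
\mathcal N_\nu(\lambda)\lesssim\frac1{|F_1|s}\qquad\text{if }\lambda=\lambda_\nu(s).
\end{equation}
The functions $\Phi_\nu(s)=\lambda_\nu(s)[s]^{-\beta}$ are gauges as well, and
$$\Phi_1\Phi_2\Phi_3=L\phi,\qquad L=|F_1|^{1+\frac1{p_1}}|F_2|^{\frac1{p_2}}.$$
Lemma \ref{main}(a), applied to the standard controls, yields
$$|\Lambda_\Omega(f_1,f_2,f_3)|\lesssim L\sum_\nu\sum_{\lambda\in2^\Z}\Phi_\nu^{-1}(\lambda)\,\mathcal N_\nu(\lambda).$$

Write $\lambda=\Phi_\nu(z)=\lambda_\nu(s)$. Since $\lambda_\nu$ is a gauge, $s\ge z[z]^{-\beta}$. By \eqref{counts2}, the corresponding summand is $O([z]^\beta/|F_1|)$. The number $z$ at least doubles when $\lambda$ does, so the sum is $O(1/|F_1|)$. This is the required bound. \qed

\subsection{Proof of Proposition \ref{prop2}}
We may assume that all functions are bounded and compactly supported. Put $q_1=p_1$ and $q_2=p_2$. Put $q_3=p_3'$ if $p_3>1$, and $q_3=2$ if $p_3=1$. At most one $q_\nu$ is less than $2$, so we can choose
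$$\rho_\nu>r_\nu>\max\{2,q_\nu'\},\qquad\sum_\nu\frac1{\rho_\nu}>1,\qquad K=\max_\nu\rho_\nu.$$
Use the standard controls with $\Phi_\nu(s)=s^{1/\rho_\nu}$. By \eqref{count},
$$\sum_I\|\mu^\nu_I\|\one_I\le3\sum_{\lambda<\V^{r_\nu}f_\nu}\lambda^{\rho_\nu-r_\nu}(\V^{r_\nu}f_\nu)^{r_\nu}\lesssim(\V^{r_\nu}f_\nu)^{\rho_\nu}.$$
Since $\varpi_I\lesssim(\M\one_I)^{\rho_\nu}$, the Fefferman--Stein maximal inequality and \eqref{var} give
\begin{equation}\label{Abound}
\|A_\nu\|_{q_\nu}\lesssim\|f_\nu\|_{q_\nu}.
\end{equation}
For $p_3>1$, we conclude by Lemma \ref{main}(b) and H\"older's inequality.

Now let $p_3=1$ and $\|f_1\|_{p_1}=\|f_2\|_{p_2}=1$. Then $u=A_1A_2$ has $\|u\|_1\lesssim1$. For large $C$, the open set $O=\{\M u>C\}$ has measure at most $\frac12$. By dilation invariance, it suffices to prove that
$$|\Lambda_\Omega(f_1,f_2,f_3)|\lesssim1\qquad\text{when }|f_3|\le\one_{G\setminus O},\ G\text{ bounded},\ |G|=1.$$
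Let $Q$ range over the maximal dyadic intervals with $7Q\subset O$. They partition $O$, and $\int_Qu\lesssim|Q|$. We will modify the control of $f_3$ so that $A_3$ becomes essentially constant on each $Q$.

For $|Q|=2^k$ put $\kappa_Q=C(\tau^3_{c(Q),k}+\widetilde\tau^3_{c(Q),k})$. We claim that, for a suitable $C$,
\begin{equation}\label{allomega}
|S_\omega f_3(y)|\le\kappa_Q(\omega)^{1/\rho_3}\qquad\text{for all }y\in3Q\text{ and all bounded open }\omega.
\end{equation}
If $|\omega|\le2^{-k}$, this is Lemma \ref{point}. Otherwise take a Schwartz function $\psi$ of integral one with $\widehat\psi$ supported in $[-1,1]$. Because $f_3$ vanishes on $[y-2^k,y+2^k]$,
$$S_\omega f_3(y)=\int\psi(z)\,(S_\omega-S_{\omega+2^{-k}z})f_3(y)\,\d z.$$
The operator in parentheses is a difference of two projections, to intervals of length $2^{-k}|z|$ issuing from the endpoints of $\omega$. By Lemma \ref{point} and \eqref{smear}, the integrand is at most a constant times $|\psi(z)|(1+|z|)^2\,\widetilde\tau^3_{c(Q),k}(\omega)^{1/\rho_3}$. This proves \eqref{allomega}.

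Discard $\mu^3_I$ whenever $I\subset3Q$ and $|I|\le|Q|$ for some $Q$. Then assign the measure $\kappa_Q$ to each $Q$. The result is again a control for $f_3$. Indeed, if the interval $I'\supset I$ serving a tile in \eqref{control} was discarded because of $Q$, then $Q$ serves that tile by \eqref{allomega}.

Let $A_3'$ be the function associated with the new control. We have $\|\kappa_Q\|\lesssim\inf_QA_3^{\rho_3}$. The Fefferman--Stein inequality and \eqref{Abound} thus give $\|A_3'\|_2\lesssim\|A_3\|_2\lesssim1$.

Every $I$ that now carries a nonzero measure satisfies $|I|+\dist(I,Q)\gtrsim|Q|$ for all $Q$. For the retained intervals this holds by construction, and for the Whitney intervals it holds by their maximality. Hence $\sup_QA_3'\lesssim\inf_QA_3'$.

Let $\bar u$ equal $u$ outside $O$, and equal the average of $u$ on each $Q$. Then $\|\bar u\|_1+\|\bar u\|_\infty\lesssim1$. By Lemma \ref{main}(b),
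$$|\Lambda_\Omega(f_1,f_2,f_3)|\lesssim\int uA_3'\lesssim\int\bar uA_3'\le\|\bar u\|_2\|A_3'\|_2\lesssim1.$$
The proof is complete. \qed

\section{Concluding remarks}

Our argument relies on the exact identity \eqref{flip}, and it does not allow arbitrary signs at different scales. In particular, it does not decide whether the uniform bounds of \cite{DP2} for general symbols singular along a line extend to $p_3=\frac23$.

The staircases in the proof of Theorem \ref{thm3} show that $L^{\frac23,\infty}$ cannot be replaced by $L^{\frac23}$ in Theorem \ref{thm1}. We do not know whether this replacement is possible for a single smooth arc of nonzero curvature.

\begin{thebibliography}{99}
\bibitem{AG1} N. J. Alves and L. Grafakos, \emph{The bilinear Hilbert transform in the full range of exponents}, arXiv:2612.22828.
\bibitem{AG2} N. J. Alves and L. Grafakos, \emph{Uniform quantitative bounds for the bilinear Hilbert transforms}, arXiv:2612.41709.
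\bibitem{CYYZ} M. Cao, D. Yang, W. Yuan and Y. Zhao, \emph{The bilinear Hilbert transform in the full H\"older range}, arXiv:2612.20981.
\bibitem{Ca} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966).
\bibitem{CHL} J. Chen, M. Hsu and F. Y.-H. Lin, \emph{A sharp H\"ormander condition for bilinear Fourier multipliers with Lipschitz singularities}, arXiv:2403.04721.
\bibitem{Ch} M. Christ, \emph{On the restriction of the Fourier transform to curves: endpoint results and the degenerate case}, Trans. Amer. Math. Soc. 287 (1985).
\bibitem{Ci} V. Ciccone, \emph{A note on bilinear multipliers with convex singularities}, arXiv:2505.04517.
\bibitem{DD} C. Demeter and F. Di Plinio, \emph{Endpoint bounds for the quartile operator}, J. Fourier Anal. Appl. 19 (2013).
\bibitem{DG} C. Demeter and S. Z. Gautam, \emph{Bilinear Fourier restriction theorems}, J. Fourier Anal. Appl. 18 (2012).
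\bibitem{DP1} F. Di Plinio, \emph{The critical line for modulation invariant bilinear multipliers}, arXiv:2611.02768.
\bibitem{DP2} F. Di Plinio, \emph{Uniform bounds for bilinear multipliers singular along a line}, arXiv:2612.45017.
\bibitem{DT} F. Di Plinio and C. Thiele, \emph{Endpoint bounds for the bilinear Hilbert transform}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{DMT} Y. Do, C. Muscalu and C. Thiele, \emph{Variational estimates for the bilinear iterated Fourier integral}, J. Funct. Anal. 272 (2017).
\bibitem{GL1} L. Grafakos and X. Li, \emph{The disc as a bilinear multiplier}, Amer. J. Math. 128 (2006).
\bibitem{GL2} L. Grafakos and X. Li, \emph{On the bilinear ball multiplier}, arXiv:2612.39957.
\bibitem{Gu} M. Gubinelli, \emph{Controlling rough paths}, J. Funct. Anal. 216 (2004).
\bibitem{Hu} B. Hu, \emph{Weak $L^{2/3}$ bounds for the bilinear Hilbert transform}, arXiv:2611.13598.
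\bibitem{Ja} S. Janson, \emph{On interpolation of multi-linear operators}, in: Function spaces and applications, Lecture Notes in Math. 1302, Springer, 1988.
\bibitem{LT} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. 149 (1999).
\bibitem{LT3} M. Lacey and C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. 7 (2000).
\bibitem{OSTTW} R. Oberlin, A. Seeger, T. Tao, C. Thiele and J. Wright, \emph{A variation norm Carleson theorem}, J. Eur. Math. Soc. 14 (2012).
\bibitem{ST} O. Saari and C. Thiele, \emph{Paraproducts for bilinear multipliers associated with convex sets}, arXiv:2102.10305.
\bibitem{STW} E. M. Stein, M. H. Taibleson and G. Weiss, \emph{Weak type estimates for maximal operators on certain $H^p$ classes}, Rend. Circ. Mat. Palermo (2), suppl. 1 (1981).
\bibitem{Th} C. Thiele, \emph{A uniform estimate}, Ann. of Math. 156 (2002).
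\bibitem{UW} G. Uraltsev and M. Warchalski, \emph{The full range of uniform bounds for the bilinear Hilbert transform}, preprint, 2022.
\bibitem{Yo} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).
\end{thebibliography}
\end{document}
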